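\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Lipschitz isomorphisms and smoothness]
{Lipschitz isomorphisms of separable Banach spaces do not preserve
higher order smoothness}
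\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a subspace $Z$ of a space $C(K)$, with $K$ countable and
compact, which is Lipschitz isomorphic to $Z\oplus V$ for every
superreflexive space $V$ with an unconditional basis. Consequently, a
separable Banach space with a $C^\infty$-smooth norm can be Lipschitz
isomorphic to a space without a $C^2$-smooth bump function, although the
existence of a $C^1$-smooth norm is a Lipschitz invariant of separable
spaces. The same example shows that isomorphic polyhedrality is not a
Lipschitz invariant, and that the theorem of Godefroy, Kalton, and Lancien
on subspaces of $c_0$ does not extend to subspaces of $C(K)$ for all
countable compacta $K$.
\end{abstract}
\maketitle

\section{Introduction and main results}

Two Banach spaces are \emph{Lipschitz isomorphic} if there is a Lipschitz
bijection between them with Lipschitz inverse. A basic task of the nonlinear
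theory of Banach spaces is to decide which linear properties survive such a
bijection. Accounts of the subject and of its open problems can be found in
\cite{BaudierLancien,BL,GLZ,GMZ}. Many classical results rest on
differentiation: a separable space which admits a bi-Lipschitz embedding
into a space with the Radon--Nikod\'ym property embeds into it linearly
\cite[Chapter~7]{BL}.

This paper is concerned with smoothness. For smoothness of the first order
the answer is known. A separable space has an equivalent $C^1$-smooth norm
exactly when its dual is separable \cite[Chapter~II]{DGZ}, and separability
of the dual is a Lipschitz invariant by Preiss's differentiability theorem
\cite{Preiss}; see also \cite{BJLPS}. As far as we know, the corresponding
question for $C^2$ or $C^\infty$ smoothness has remained open. The difficulty
lies in spaces containing $c_0$. Indeed, a separable space which has a
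$C^2$-smooth bump function and does not contain $c_0$ is superreflexive
\cite[Chapter~V]{DGZ}, so any space Lipschitz isomorphic to it embeds into
it linearly and inherits its smoothness.

In the presence of $c_0$, the main positive result is the theorem of
Godefroy, Kalton, and Lancien \cite{GKL}: a space which is Lipschitz
isomorphic to a subspace of $c_0$ is linearly isomorphic to a subspace of
$c_0$. In particular, it has an equivalent $C^\infty$-smooth norm and an
equivalent polyhedral norm. The next natural class of spaces with both
properties consists of the subspaces of $C(K)$, where $K$ is a countable
compact space.

In the opposite direction, separable spaces which are Lipschitz isomorphic
but not linearly isomorphic were recently constructed in \cite{OAI1}. A
separable space $X$ which does not contain $c_0$ and is Lipschitz isomorphic
to $X\oplus c_0$ was given in \cite{OAI2}, and Tanaka \cite{Tanaka} obtained
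nonisomorphic spaces at Lipschitz distance one. Our main result shows that
Lipschitz rigidity fails even for spaces with $C^\infty$-smooth norms, and
that smoothness itself can be lost. Throughout the paper, $\Theta$ stands for
the countable compact ordinal interval $[0,\omega^{\omega^2}]$.

\begin{thmx}\label{thm:main}
There is a closed subspace $Z$ of $C(\Theta)$ such that $Z\oplus V$ is
Lipschitz isomorphic to $Z$ for every superreflexive Banach space $V$ with
an unconditional basis.
\end{thmx}

Every subspace of $C(\Theta)$ has an equivalent $C^\infty$-smooth norm
\cite{Hajek} and an equivalent polyhedral norm \cite{Fonf}. It is also
$c_0$-saturated, that is, each of its closed infinite-dimensional subspaces
contains a copy of $c_0$ \cite{PS}. On the other hand, $\ell_p$ with $1<p<2$
has no $C^2$-smooth bump function \cite[Chapter~V]{DGZ}, and it has no
equivalent polyhedral norm because it does not contain $c_0$ \cite{Fonf}.
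The pair $Z$, $Z\oplus\ell_{3/2}$ therefore gives the following.

\begin{corollary}
None of the following properties of a separable Banach space is preserved
by Lipschitz isomorphisms:
\begin{enumerate}[$(a)$]
\item having an equivalent $C^k$-smooth norm, where $2\le k\le\infty$;
\item having a $C^k$-smooth bump function, where $2\le k\le\infty$;
\item having an equivalent polyhedral norm;
\item being $c_0$-saturated;
\item being isomorphic to a subspace of $C(K)$ for some countable compact $K$.
\end{enumerate}
\end{corollary}

The linear precursors of Theorem~\ref{thm:main} are the examples of Leung
\cite{Leung} and Gasparis \cite{Gasparis} of $c_0$-saturated and polyhedral
spaces with reflexive quotients. A quotient map alone cannot produce the
required Lipschitz isomorphism. By a theorem of Godefroy and Kalton
\cite{GK}, a linear quotient map onto a separable space which has a Lipschitz
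right inverse also has a linear one. We shall instead store the vectors of
$V$ in coordinates whose location depends on the vector.

The proof has three ingredients. Let us call a Banach space $V$
\emph{admissible} if it has a normalized $1$-unconditional basis with respect
to which it is $p$-convex with constant one for some $1<p\le2$; see
Section~\ref{ssec:lattices}. The first ingredient is a map which exchanges a
vector of $V$ with a part of a vector of a larger space $U$.

\begin{thmx}\label{thm:exchange}
Let $V$ be admissible. There are a Banach space $U$ and Lipschitz maps
$R:V\oplus U\to V$ and $q:V\oplus U\to U$ vanishing at the origin such that
\begin{equation}\label{eq:contraction}
 \norm{R(v,u)-R(v',u')}\le\tfrac12\norm{v-v'}+2\norm{u-u'}
\end{equation}
for all $v,v'\in V$ and $u,u'\in U$, and such that the map
$\Sigma(v,u)=(R(v,u),\,u+q(v,u))$ satisfies
\begin{equation}\label{eq:involution}
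 \Sigma(-\Sigma(x))=-x,\qquad x\in V\oplus U.
\end{equation}
\end{thmx}

Linear maps with these properties are easy to find. The purpose of the
particular construction in Section~\ref{sec:exchange} is to make the next
theorem true. It is the main step and is proved in
Section~\ref{sec:factorization}.

\begin{thmx}\label{thm:factorization}
Let $V$ be admissible and let $U$ and $q$ be as constructed in
Section~\ref{sec:exchange}. There are a closed subspace $Y$ of $C(\Theta)$, a
bounded linear operator $Q:Y\to U$, and a Lipschitz map $F:V\oplus U\to Y$
with $F(0)=0$ such that $q=Q\circ F$.
\end{thmx}

The last ingredient turns such a factorization into a Lipschitz isomorphism.
Its proof is in Section~\ref{sec:absorption}.

\begin{thmx}\label{thm:absorption}
Let $V,U,Y$ be Banach spaces and let $R,q$ satisfy the conclusions of
Theorem~\ref{thm:exchange}. Suppose that $q=Q\circ F$, where $Q:Y\to U$ is
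bounded and linear, $F:V\oplus U\to Y$ is Lipschitz, and $F(0)=0$. Then
$V\oplus c_0(Y)$ is Lipschitz isomorphic to $c_0(Y)$.
\end{thmx}

The general plan of building a bi-Lipschitz map on an auxiliary space and
transferring it to a new space by factoring its nonlinear part through a
linear operator is due to \cite{OAI1,OAI2}. Slowly varying rotations were
used earlier to construct Lipschitz isomorphisms by Ives and Preiss
\cite{IvesPreiss}. What is new here is a choice of the rotations for which
the factorization passes through a subspace of $C(K)$ with $K$ countable.

The main result follows from these three theorems. We write $\sim$ for
Lipschitz isomorphism and $\cong$ for linear isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be Pe{\l}czy\'nski's space with a normalized $1$-unconditional basis
such that every normalized unconditional basis is equivalent to one of its
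subsequences \cite[Theorem~2.d.10]{LT1}. For $m\in\N$ let $P_m$ be the
$(1+\frac1m)$-convexification of $P$ and put $W_m=c_0(P_m)$. The space $W_m$
is admissible. By Theorems~\ref{thm:exchange}--\ref{thm:absorption} there is
a closed subspace $Z_m$ of $c_0(C(\Theta))$ with $Z_m\oplus W_m\sim Z_m$. Let
$Z=(\bigoplus_m Z_m)_{c_0}$. Since $c_0(C(\Theta))\cong C(\Theta)$ by
\cite{BP}, we may replace $Z$ by an isomorphic copy in $C(\Theta)$.

Let $V$ be a superreflexive space with an unconditional basis. It has
nontrivial type, so after renorming it is $p$-convex with constant one for
some $p=1+\frac1m$ \cite[Theorem~1.f.7 and Proposition~1.d.8]{LT2}. The
normalized basis of its $p$-concavification is equivalent to a subsequence of
the basis of $P$. Hence $V$ is isomorphic to a complemented subspace of
$P_m$, and so $W_m\oplus V\cong W_m$. Therefore
\[
 Z_m\oplus V\sim Z_m\oplus W_m\oplus V\cong Z_m\oplus W_m\sim Z_m .
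\]
As $Z_m$ is complemented in $Z$, we obtain $Z\oplus V\sim Z$.
\end{proof}

\begin{remark}
By \cite{GKL}, the space $C(\Theta)$ in Theorem~\ref{thm:main} cannot be
replaced by $c_0$. In the classification of \cite{BP} there is exactly one
isomorphism class between the two, that of $C([0,\omega^\omega])$, and our
proof does not decide this case. Nor does it decide whether $C(\Theta)$
itself is determined by its Lipschitz structure.
\end{remark}

\section{Preliminaries}

We work over the reals and put $\N=\{1,2,\dots\}$. The closed unit ball of $X$
is denoted by $B_X$, and Euclidean norms are denoted by $|\cdot|$. For
$x\ne0$ we write $\bar x=x/\norm x$. Recall that
\begin{equation}\label{eq:normalization}
 \max\{\norm x,\norm{x'}\}\,\norm{\bar x-\bar x'}\le2\norm{x-x'} .
\end{equation}
Consequently, if $f$ is an $L$-Lipschitz map from $B_X$ to a Banach space and
$f(0)=0$, then its \emph{homogenization}, given by $x\mapsto\norm xf(\bar x)$
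and $0\mapsto0$, is $3L$-Lipschitz on $X$.

\subsection{Unconditional sums of Euclidean spaces}\label{ssec:lattices}

A space $V$ with a normalized $1$-unconditional basis $(e_n)$ is
\emph{$p$-convex with constant one} if
\[
 \Bigl\lVert\Bigl(\sum_r|v^r|^p\Bigr)^{1/p}\Bigr\rVert
 \le\Bigl(\sum_r\norm{v^r}^p\Bigr)^{1/p}
\]
for all finite families $(v^r)$ in $V$, the operations on the left being
coordinatewise. Assume this holds with $1<p\le2$ and let $p'=p/(p-1)$.

Let $H_n$, $n\in\N$, be finite-dimensional Euclidean spaces with fixed
orthonormal bases. Their \emph{$V$-sum} $U$ consists of the sequences
$u=(u_n)$ with $u_n\in H_n$ and $\sum_n|u_n|e_n\in V$, normed by
$\norm u=\norm{\sum_n|u_n|e_n}$. The orthonormal bases together form a
normalized $1$-unconditional basis of $U$; let $I$ be its index set. We regard
elements of $U$ and of $U^*$ as functions on $I$. Multiplication by the
indicator function $\one_J$ of a set $J\subset I$ is a contraction on both
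spaces.

Since $p\le2$, disjointly supported vectors $u^r$ in $U$, as well as in $V$,
satisfy $\norm{\sum_ru^r}^p\le\sum_r\norm{u^r}^p$. By duality,
\begin{equation}\label{eq:lower}
 \sum_r\norm{a\one_{J_r}}^{p'}\le\norm a^{p'}
\end{equation}
whenever $a\in U^*$ and the sets $J_r\subset I$ are pairwise disjoint.

\begin{lemma}\label{lem:splitting}
Let $\nu:I\to\N$ be any function, let $a\in B_{U^*}$, and let $\eps>0$. There
are integers $0\le m\le\eps^{-p'}$ and $0=n_0<n_1<\dots<n_m$ such that
\[
 \norm{a\one_{\{n_{s-1}<\nu<n_s\}}}\le\eps\quad(1\le s\le m),
 \qquad \norm{a\one_{\{\nu>n_m\}}}\le\eps .
\]
\end{lemma}

\begin{proof}
Let $n_s$ be the least $n>n_{s-1}$ with
$\norm{a\one_{\{n_{s-1}<\nu\le n\}}}>\eps$, as long as such an $n$ exists. By
\eqref{eq:lower} the process stops after $m\le\eps^{-p'}$ steps. The last
estimate follows from the density of finitely supported vectors in $U$.
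\end{proof}

\subsection{Countable compact spaces}\label{ssec:countable}

The \emph{height} of a countable compact space $K$ is the least ordinal
$\beta$ for which the Cantor--Bendixson derivative $K^{(\beta)}$ is empty. We
use the following standard facts. The height does not increase on passing to
closed subsets or continuous images. The height of a finite union of compact
sets is the maximum of their heights. The Cantor--Bendixson rank of a point
of a product of two spaces is the natural sum of the ranks of its
coordinates. Hence, for $\alpha\in\{\omega,\omega^2\}$, the class of spaces of
height less than $\alpha$ is closed under finite products.

Finally, if $K^{(\omega^2)}$ has at most one point, then $K$ is homeomorphic
to a clopen subset of $\Theta$ by the Mazurkiewicz--Sierpi\'nski theorem
\cite{MS}. In this case $C(K)$ embeds linearly and isometrically into
$C(\Theta)$.

\section{Construction of the exchange map}\label{sec:exchange}

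Here we prove Theorem~\ref{thm:exchange}. Fix an admissible space $V$ with
basis $(e_n)$ and exponent $p$. The $n$-th coordinate of $v$ will be exchanged
with the component of $u_n$ along a unit vector $\xi_n$. This vector records
the first few coordinates of the displacement of $u$. The smaller the $n$-th
tail of $(v,u)$ is, the more coordinates it records and the more precisely it
does so.

\smallskip
{\bf Step 1.} The space $U$.
\smallskip

Define recursively finite sets $I_j,\Lambda_j$ and integers $N_j$, $j\in\N$, by
\begin{gather*}
 I_j=\{(n,l,\lambda):1\le l\le n<j,\ \lambda\in\Lambda_l\},\\
 N_j=\max\{1,\,j|I_j|^2\},\qquad
 \Lambda_j=\bigl(N_j^{-1}\Z\cap[-2,2]\bigr)^{I_j}.
\end{gather*}
Thus $I_1=\emptyset$, the set $\Lambda_1$ is a singleton, and the sequences
$(I_j)$ and $(N_j)$ are increasing. Put $I=\bigcup_jI_j$. We call $n$ the
\emph{position} and $l$ the \emph{level} of an index $(n,l,\lambda)\in I$. The
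level never exceeds the position, and $I_j$ is the set of indices with
position less than $j$.

Let $H_n=\ell_2(\Lambda_1)\oplus_2\dots\oplus_2\ell_2(\Lambda_n)$ and let $U$
be the $V$-sum of these spaces. Its basis is indexed by $I$. We norm
$E=V\oplus U$ as the $V$-sum of the spaces $\R\oplus_2H_n$. That is, for
$x=(v,u)$ we put $x_n=(v_n,u_n)$ and $\norm x=\norm{\sum_n|x_n|e_n}$. Then
\[
 \max\{\norm v,\norm u\}\le\norm x\le\norm v+\norm u .
\]

Let $\chi(t)=\cos(\pi t/2)$ for $|t|\le1$ and $\chi(t)=0$ otherwise. The curve
$t\mapsto(\chi(t-l))_{l\in\Z}$ is $2$-Lipschitz and lies in the unit sphere of
$\ell_2(\Z)$. Therefore
\[
 \eta_j(y)=\Bigl(\prod_{i\in I_j}\chi\bigl(N_j(y_i-\lambda_i)\bigr)
 \Bigr)_{\lambda\in\Lambda_j},\qquad y\in[-2,2]^{I_j},
\]
defines a Lipschitz map into the unit sphere of $\ell_2(\Lambda_j)$. Let $L_j$
be its Lipschitz constant with respect to the supremum norm on the cube. The
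map $\eta_1$ is constant, so $L_1=0$.

\smallskip
{\bf Step 2.} A slowly growing function.
\smallskip

Fix $\kappa\in(0,1)$ with $4\kappa(\sum_{k\ge1}k^{-p})^{1/p}\le\frac1{100}$.
We claim that there is a nonincreasing function
$\vartheta:(0,1]\to[1,\infty)$ with $\lim_{t\to0}\vartheta(t)=\infty$ such that,
for all integers $k\ge0$,
\begin{enumerate}[$(i)$]
\item $\vartheta(2^{-k})\le k+1$;
\item $\vartheta$ is $\frac{\kappa2^{k+1}}{k+1}$-Lipschitz on $[2^{-k-1},1]$;
\item $L_j\le\kappa2^{k/2}$ whenever $j<\vartheta(2^{-k-1})+1$.
\end{enumerate}

Put $\vartheta_0=1$. If $L_j\le\kappa2^{k/2}$ for all $j<\vartheta_k+2$, put
$\vartheta_{k+1}=\vartheta_k+\frac\kappa{k+1}$. Otherwise put
$\vartheta_{k+1}=\vartheta_k$. If $(\vartheta_k)$ were bounded, the first
alternative would occur for all large $k$, which is impossible because the
harmonic series diverges. So $\vartheta_k\to\infty$. Let
$\vartheta(2^{-k})=\vartheta_k$ and interpolate linearly. Then $(i)$ is clear,
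$(ii)$ holds because $2^{k+1}/(k+1)$ is nondecreasing, and $(iii)$ follows by
induction from $L_1=0$.

\smallskip
{\bf Step 3.} A map $g:B_E\to U$.
\smallskip

For $x=(v,u)\in B_E$ and $n\in\N$ put
\[
 \tau_n(x)=\max\Bigl\{2^{1-n},\
 \Bigl\lVert\sum_{m\ge n}|x_m|e_m\Bigr\rVert\Bigr\}.
\]
Each $\tau_n$ is $1$-Lipschitz, the sequence $(\tau_n(x))$ decreases to $0$,
and $1\le\vartheta(\tau_n(x))\le n$ by $(i)$. By recursion on $n$ define
$\xi_n(x),g_n(x)\in H_n$ by
\begin{equation}\label{eq:definition}
\begin{aligned}
 \xi_n(x)&=\Bigl(\chi\bigl(\vartheta(\tau_n(x))-j\bigr)\,
 \eta_j\bigl(g(x)|_{I_j}\bigr)\Bigr)_{j=1}^n,\\
 g_n(x)&=\bigl(v_n-\langle u_n,\xi_n(x)\rangle\bigr)\,\xi_n(x).
\end{aligned}
\end{equation}
Here $g(x)|_{I_j}$ is the family of all coordinates of
$g_1(x),\dots,g_{j-1}(x)$, which have already been defined. Inductively,
$|\xi_n(x)|=1$ and $|g_n(x)|\le\sqrt2\,|x_n|<2$. So the recursion makes sense,
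$g(x)=(g_n(x))$ belongs to $U$, and $g(0)=0$. For $i\in I$ we write $g(x)(i)$
for the $i$-th coordinate of $g(x)$.

\smallskip
{\bf Step 4.} For $x,x'\in B_E$ put $\mu_n=\min\{|x_n|,|x_n'|\}$ and
\[
 d(x,x')=\Bigl\lVert\sum_n\mu_n\,|\xi_n(x)-\xi_n(x')|\,e_n\Bigr\rVert .
\]
Then
\begin{equation}\label{eq:slow}
 \norm{g(x)-g(x')}\le2\norm{x-x'},\qquad
 d(x,x')\le\tfrac3{100}\norm{x-x'} .
\end{equation}

Set $\rho=\norm{x-x'}+\norm{g(x)-g(x')}$ and partition $\N$ into the sets
\[
 A_k=\bigl\{n:2^{-k-1}<\min\{\tau_n(x),\tau_n(x')\}\le2^{-k}\bigr\},
 \qquad k\ge0 .
\]
If $n\in A_k$, only levels $j<\vartheta(2^{-k-1})+1$ contribute to $\xi_n(x)$
and $\xi_n(x')$. Thus $(ii)$ and $(iii)$ give
\[
 |\xi_n(x)-\xi_n(x')|
 \le\frac{\kappa2^{k+2}}{k+1}\norm{x-x'}+\kappa2^{k/2}\norm{g(x)-g(x')}
 \le\frac{\kappa2^{k+2}}{k+1}\,\rho .
\]
Considering the least element of $A_k$, we see that
$\norm{\sum_{n\in A_k}\mu_ne_n}\le2^{-k}$. Hence the part of the sum defining
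$d(x,x')$ which is indexed by $A_k$ has norm at most $4\kappa\rho/(k+1)$.
These parts are disjointly supported, so $d(x,x')\le\rho/100$ by the choice
of $\kappa$.

For a unit vector $\xi\in H_n$ consider the operator
$T_\xi(t,h)=(t-\langle h,\xi\rangle)\xi$ from $\R\oplus_2H_n$ to $H_n$. We have
$\norm{T_\xi}=\sqrt2$ and $\norm{T_\xi-T_{\xi'}}\le3|\xi-\xi'|$. Applying the
second estimate to the shorter of $x_n,x_n'$, we get
\[
 |g_n(x)-g_n(x')|\le\sqrt2\,|x_n-x_n'|+3\mu_n|\xi_n(x)-\xi_n(x')| .
\]
Thus $\norm{g(x)-g(x')}\le\sqrt2\norm{x-x'}+\frac3{100}\rho$. This implies the
first inequality in \eqref{eq:slow}. In turn $\rho\le3\norm{x-x'}$, which gives
the second one.

\smallskip
{\bf Step 5.} The maps $q$ and $R$, and the proof of \eqref{eq:contraction}.
\smallskip

Let $q:E\to U$ be the homogenization of $g$. It is Lipschitz by Step~4. Put
$R(0)=0$ and
\[
 R(x)=\sum_n\langle u_n,\xi_n(\bar x)\rangle e_n,\qquad x=(v,u)\ne0 .
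\]
As $\norm{R(x)}\le\norm u$, inequality \eqref{eq:contraction} holds if one of
the two points is the origin. For nonzero $x=(v,u)$ and $x'=(v',u')$, the
$n$-th coordinate of $R(x)-R(x')$ is bounded in absolute value by
\[
 |u_n-u_n'|+\min\{|u_n|,|u_n'|\}\,|\xi_n(\bar x)-\xi_n(\bar x')| .
\]
By \eqref{eq:slow} and \eqref{eq:normalization},
\begin{align*}
 \norm{R(x)-R(x')}
 &\le\norm{u-u'}+\max\{\norm x,\norm{x'}\}\,d(\bar x,\bar x')\\
 &\le\norm{u-u'}+\tfrac6{100}\norm{x-x'},
\end{align*}
and \eqref{eq:contraction} follows.

\smallskip
{\bf Step 6.} Proof of \eqref{eq:involution}.
\smallskip

Since $\Sigma$ is positively homogeneous, we may assume that $\norm x=1$. Put
$\zeta_n=(1,-\xi_n(x))$, so that $|\zeta_n|^2=2$. The definitions give
\[
 g_n(x)=\langle x_n,\zeta_n\rangle\xi_n(x),\qquad
 \Sigma(x)_n=x_n-\langle x_n,\zeta_n\rangle\zeta_n .
\]
Thus $\Sigma(x)_n$ is the reflection of $x_n$ in the hyperplane
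$\zeta_n^\perp$. Let $y=-\Sigma(x)$. Then $|y_n|=|x_n|$ and
$\langle y_n,\zeta_n\rangle=\langle x_n,\zeta_n\rangle$ for all $n$. In
particular, $\norm y=1$ and $\tau_n(y)=\tau_n(x)$. Induction on $n$ in
\eqref{eq:definition} now shows that $\xi_n(y)=\xi_n(x)$ and $g_n(y)=g_n(x)$.
Hence $\Sigma(y)_n$ is obtained from $y_n$ by the same reflection, so it
equals $-x_n$. This finishes the proof of Theorem~\ref{thm:exchange}.

\section{Thin sets of Lipschitz functions}\label{sec:thin}

This section gives a criterion for a Lipschitz map to factor through a
subspace of $C(\Theta)$. Let $\LL$ be the Banach space of Lipschitz functions
$f:B_E\to\R$ with $f(0)=0$, normed by the Lipschitz constant
$\norm f_{\Lip}$. Compactness, closures and heights of subsets of $\LL$ refer
to the topology of pointwise convergence. In this topology $B_\LL$ is compact,
and it is metrizable because $E$ is separable. Boundedness always refers to
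the norm.

Let $\alpha\in\{\omega,\omega^2\}$. We say that $\mathcal A\subset\LL$ is
\emph{$\alpha$-thin} if for each $\eps>0$ there is a bounded countable compact
set $C\subset\LL$ of height less than $\alpha$ with
$\mathcal A\subset C+\eps B_\LL$. A sequence $(\mathcal A_n)$ of subsets of
$\LL$ is \emph{vanishing} if its union is bounded and
\[
 \lim_n\ \sup_{f\in\mathcal A_n}|f(x)|=0\qquad\text{for each }x\in B_E .
\]

\begin{lemma}\label{lem:union}
Let $(C_n)$ be a vanishing sequence of countable compact sets and let $\beta$
be an ordinal with $C_n^{(\beta)}=\emptyset$ for all $n$. Then
$C=\{0\}\cup\bigcup_nC_n$ is compact and $C^{(\beta)}\subset\{0\}$.
\end{lemma}

\begin{proof}
Each neighbourhood of $0$ contains all but finitely many of the sets $C_n$.
Hence $C$ is compact, and each nonzero point of $C$ has a relative
neighbourhood contained in a finite union of the sets $C_n$. Such a point
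does not belong to $C^{(\beta)}$.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\alpha\in\{\omega,\omega^2\}$.
\begin{enumerate}[$(a)$]
\item Subsets and finite algebraic sums of $\alpha$-thin sets are
$\alpha$-thin. If for each $\eps>0$ there is an $\alpha$-thin set
$\mathcal A_\eps$ with $\mathcal A\subset\mathcal A_\eps+\eps B_\LL$, then
$\mathcal A$ is $\alpha$-thin.
\item Let $(\mathcal A_n)$ be a vanishing sequence. If each $\mathcal A_n$
spans a finite-dimensional space, then $\bigcup_n\mathcal A_n$ is
$\omega$-thin. If each $\mathcal A_n$ is $\omega$-thin, then
$\bigcup_n\mathcal A_n$ is $\omega^2$-thin.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$: The sum of two compact sets is a continuous image of their product, so
Section~\ref{ssec:countable} applies. The rest is immediate from the
definition.

$(b)$: Given $\eps>0$, choose countable compact sets $C_n$ with
$\mathcal A_n\subset C_n+\frac\eps nB_\LL$. They can be taken finite in the
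first case and of finite height in the second. The inclusion remains true
after intersecting $C_n$ with the compact set
$\overline{\mathcal A_n}+\frac\eps nB_\LL$. After this change $(C_n)$ is
vanishing, and we apply Lemma~\ref{lem:union} with $\beta=1$ or
$\beta=\omega$, respectively.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $g:B_E\to U$ be a Lipschitz map with $g(0)=0$ such that
$\{a\circ g:a\in B_{U^*}\}$ is $\omega^2$-thin. Then there are a closed
subspace $Y$ of $C(\Theta)$, a bounded linear operator $Q:Y\to U$, and a
Lipschitz map $G:B_E\to Y$ with $G(0)=0$ and $g=Q\circ G$.
\end{proposition}

\begin{proof}
For $l\ge0$ let $C_l$ witness thinness for $\eps=4^{-l}$. Put $K_0=C_0$ and
\[
 K_l=2^l\bigl((C_l-C_{l-1})\cap5\cdot4^{-l}B_\LL\bigr),\qquad l\ge1 .
\]
These are countable compact sets of height less than $\omega^2$, and they form
a vanishing sequence. By Lemma~\ref{lem:union}, the set
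$K=\{0\}\cup\bigcup_lK_l$ is compact and $K^{(\omega^2)}\subset\{0\}$. So $C(K)$
embeds into $C(\Theta)$. Define $G:B_E\to C(K)$ by $G(x)(f)=f(x)$. Then
$G(0)=0$, and $G$ is Lipschitz because $K$ is bounded. Let $Y$ be the closed
linear span of $G(B_E)$.

Given $a\in B_{U^*}$, choose $f_l\in C_l$ with
$\norm{a\circ g-f_l}_{\Lip}\le4^{-l}$. The functions $h_0=f_0$ and
$h_l=2^l(f_l-f_{l-1})$, $l\ge1$, belong to $K$, and
$a\circ g=\sum_{l\ge0}2^{-l}h_l$. For finitely many points $x^r\in B_E$ and
scalars $t_r$ we therefore have
\[
 \Bigl|a\Bigl(\sum_rt_rg(x^r)\Bigr)\Bigr|
 \le\sum_{l\ge0}2^{-l}\Bigl|\sum_rt_rh_l(x^r)\Bigr|
 \le2\Bigl\lVert\sum_rt_rG(x^r)\Bigr\rVert .
\]
Taking the supremum over $a$, we see that the assignment $G(x)\mapsto g(x)$
extends to a linear operator $Q:Y\to U$ of norm at most $2$.
\end{proof}

\section{Proof of the factorization theorem}\label{sec:factorization}

We return to the map $g$ of Section~\ref{sec:exchange} and verify the
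assumption of Proposition~\ref{prop:criterion}. We use that $g$ is
$2$-Lipschitz, that $|g_n(x)|\le\sqrt2\,|x_n|$, and the following immediate
consequence of \eqref{eq:definition}: if $(n,j,\lambda)\in\supp g(x)$, then
\begin{gather}
 \vartheta(\tau_n(x))<j+1,\label{eq:window}\\
 |g(x)(i)-\lambda_i|<1/N_j\quad\text{for all }i\in I_j.\label{eq:label}
\end{gather}

\subsection{Functionals supported on finitely many levels}

The first lemma uses \eqref{eq:window}.

\begin{lemma}\label{lem:levels}
For each $j\in\N$, the set of functions $a\circ g$, where $a\in B_{U^*}$ is
supported on indices of level at most $j$, is $\omega$-thin.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,\frac12)$ with $\vartheta(2\delta)\ge j+1$. By
\eqref{eq:window},
\begin{equation}\label{eq:cutoff}
 \tau_n(x)\le2\delta\ \Longrightarrow\ g(x)(i)=0
 \text{ for all $i$ of level $\le j$ and position $\ge n$.}
\end{equation}
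Let $\varphi:[0,1]\to[0,1]$ equal $0$ on $[0,\delta]$, equal $1$ on
$[2\delta,1]$, and be affine in between. Put $\varphi_n=\varphi\circ\tau_n$
and $c=2+2/\delta$. For each $b\in U^*$, both $\varphi_n\cdot(b\circ g)$ and
$(1-\varphi_n)\cdot(b\circ g)$ belong to $\LL$ and have norm at most
$c\norm b$.

Let $\mathcal A_n$ consist of the functions $\varphi_n\cdot(b\circ g)$, where
$b\in B_{U^*}$ is supported on positions at most $n$. This set spans a
finite-dimensional space. The sequence $(\mathcal A_n)$ is vanishing, since
for fixed $x$ we have $\varphi_n(x)=0$ for all large $n$. By
Lemma~\ref{lem:thin}$(b)$, the set $\mathcal A=\bigcup_n\mathcal A_n$ is
$\omega$-thin. It contains $0$.

Now let $a$ be as in the statement and let $\eps>0$. Apply
Lemma~\ref{lem:splitting}, with $\nu$ the position, to obtain
$0=n_0<\dots<n_m$. Let $a^s$, $b^s$ and $a^\infty$ be the restrictions of $a$
to the positions in $(n_{s-1},n_s]$, $(n_{s-1},n_s)$ and $(n_m,\infty)$,
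respectively. Then $\norm{b^s}\le\eps$ and $\norm{a^\infty}\le\eps$. By
\eqref{eq:cutoff},
\[
 h_s:=(1-\varphi_{n_s})\cdot(a^s\circ g)=(1-\varphi_{n_s})\cdot(b^s\circ g),
\]
so $\norm{h_s}_{\Lip}\le c\eps$. If $h_s(x)\ne0$, then
$\tau_{n_s}(x)<2\delta$, and \eqref{eq:cutoff} gives $h_t(x)=0$ for all $t>s$.
Thus at most one of the functions $h_s$ is nonzero at any given point. It
follows that $\norm{\sum_sh_s}_{\Lip}\le2c\eps$, and hence
\[
 \Bigl\lVert a\circ g-\sum_{s=1}^m\varphi_{n_s}\cdot(a^s\circ g)
 \Bigr\rVert_{\Lip}
 =\Bigl\lVert a^\infty\circ g+\sum_{s=1}^mh_s\Bigr\rVert_{\Lip}
 \le(2+2c)\eps .
\]
We have approximated $a\circ g$ by a sum of at most $\eps^{-p'}$ elements of
$\mathcal A$. As $c$ depends on neither $a$ nor $\eps$,
Lemma~\ref{lem:thin}$(a)$ applies.
\end{proof}

\subsection{Arbitrary functionals}

To treat all levels at once we use \eqref{eq:label}. It implies that the
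high levels of a functional can matter only at points where the early
coordinates of $g$ take values in a set of small measure. The variation of
these coordinates on such a set can be carried by a uniformly small function.

\begin{proposition}\label{prop:thin}
The set $\{a\circ g:a\in B_{U^*}\}$ is $\omega^2$-thin.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$ and an integer $M\ge\eps^{-p'}$.

\smallskip
{\bf Step 1.} Two thin sets $\mathcal G$ and $\mathcal H$.
\smallskip

Let $\mathcal G_j$ consist of the functions $b\circ g$, where $b\in B_{U^*}$ is
supported on indices of level at most $j$ and position at least $j$. Such a
function has norm at most $2$ and satisfies $|b(g(x))|\le\sqrt2\,\tau_j(x)$. So
$(\mathcal G_j)$ is vanishing. By Lemmas~\ref{lem:levels} and
\ref{lem:thin}$(b)$, the set $\mathcal G=\bigcup_j\mathcal G_j$ is
$\omega^2$-thin.

Let $\mathcal D_j$ be the finite family of all unions of at most $6M|I_j|$
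intervals of the form $[\frac l{N_j},\frac{l+1}{N_j}]\subset[-2,2]$ with
$l\in\Z$. For $D\in\mathcal D_j$ put $\psi_D(t)=\int_0^t\one_D$. Let
$\mathcal H_j$ consist of the functions
\begin{equation}\label{eq:H}
 x\longmapsto\sum_{i\in I_j}b(i)\,\psi_D\bigl(g(x)(i)\bigr),
 \qquad b\in B_{U^*},\ D\in\mathcal D_j .
\end{equation}
This set spans a finite-dimensional space. Its elements have norm at most $2$,
because $\psi_D$ is $1$-Lipschitz and the basis of $U$ is $1$-unconditional.
They are bounded in absolute value by $6M|I_j|^2/N_j\le6M/j$. By
Lemma~\ref{lem:thin}$(b)$, the set $\mathcal H=\bigcup_j\mathcal H_j$ is
$\omega$-thin. Both $\mathcal G$ and $\mathcal H$ contain $0$.

\smallskip
{\bf Step 2.} Decomposition of a functional.
\smallskip

Fix $a\in B_{U^*}$. Apply Lemma~\ref{lem:splitting}, this time with $\nu$ the
level, to obtain $0=j_0<\dots<j_m$ with $m\le M$. Let $a^s$ and $a^\infty$ be
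the restrictions of $a$ to the levels in $(j_{s-1},j_s]$ and $(j_m,\infty)$,
and put $b^s=a^s\one_{I_{j_s}}$. All indices in $I_{j_s}$ have level less than
$j_s$, and all other indices have position at least $j_s$. Therefore
\begin{equation}\label{eq:pieces}
 \norm{b^s}\le\eps,\qquad (a^s-b^s)\circ g\in\mathcal G,\qquad
 \norm{a^\infty\circ g}_{\Lip}\le2\eps .
\end{equation}
It remains to approximate $\sum_sb^s\circ g$, for which we may assume
$m\ge1$. For $1\le s\le m$ put
\[
 c^s=\sum_{s<t\le m}b^t,\qquad
 W_s=\bigl\{x\in B_E:\norm{c^s\one_{\supp g(x)}}>\eps\bigr\}.
\]
The functional $c^s$ is a restriction of $a$ and is supported on levels
greater than $j_s$. Note that $W_m=\emptyset$.

\smallskip
{\bf Step 3.} For each $s$ there is $D_s\in\mathcal D_{j_s}$ such that, for
all $i\in I_{j_s}$ and $x\in B_E$,
\begin{equation}\label{eq:cover}
 g(x)(i)\in D_s\quad\text{whenever $x\in W_s$ or $g(x)(i)=0$.}
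\end{equation}

Write $j=j_s$. If $j=1$, take $D_s=\emptyset$. Otherwise call
$x,x'\in B_E$ \emph{separated} if $|g(x)(i)-g(x')(i)|\ge2/N_j$ for some
$i\in I_j$. For such points, $\supp g(x)$ and $\supp g(x')$ have no common
index of level $l>j$. Indeed, by \eqref{eq:label} a common index would give
$|g(x)(i)-g(x')(i)|<2/N_l\le2/N_j$ for all $i\in I_l\supset I_j$.

By \eqref{eq:lower} applied to $c^s$, a set of pairwise separated points of
$W_s$ has at most $M$ elements. Take a maximal such set. Then all the numbers
$g(x)(i)$ with $x\in W_s$ and $i\in I_j$ lie in a union of at most $M|I_j|$
open intervals of length $4/N_j$. The part of each of these intervals lying in
$[-2,2]$ is covered by at most five intervals of the form used to define
$\mathcal D_j$. One more interval covers $0$. The union of these at most
$6M|I_j|$ intervals is the required set $D_s$.

\smallskip
{\bf Step 4.} For $x\in B_E$ define a finitely supported functional $r_x$ by
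\[
 r_x(i)=\sum_{s=1}^mb^s(i)\,\one_{\R\setminus D_s}\bigl(g(x)(i)\bigr),
 \qquad i\in I .
\]
Then $\norm{r_x}\le2\eps$.
\smallskip

Let $t$ be the least index with $x\notin W_t$. By \eqref{eq:cover}, the terms
with $s<t$ vanish and all terms are supported on $\supp g(x)$. The term with
$s=t$ is a restriction of $b^t$, so its norm is at most $\eps$. The
functionals $b^s$ have disjoint supports, so the sum of the terms with $s>t$
is a restriction of $c^t\one_{\supp g(x)}$. Its norm is at most $\eps$ since
$x\notin W_t$.

\smallskip
{\bf Step 5.} Let $h_s\in\mathcal H$ be given by \eqref{eq:H} with $j=j_s$,
$b=b^s$ and $D=D_s$. Then the function $f=\sum_{s=1}^m(b^s\circ g-h_s)$
satisfies $\norm f_{\Lip}\le4\eps$.
\smallskip

Fix $x,x'\in B_E$. For $t\in[0,1]$ put $x(t)=x+t(x'-x)$ and
$\gamma(t)=g(x(t))\one_{I_{j_m}}$, and denote the coordinates of $\gamma$ by
$\gamma_i$. This is a Lipschitz curve in a finite-dimensional subspace of $U$.
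So for almost all $t$ it is differentiable and
$\norm{\gamma'(t)}\le2\norm{x-x'}$.

The derivative of a Lipschitz function on an interval vanishes almost
everywhere on each of its level sets, and each $D_s$ has a finite boundary.
Hence
\[
 (\gamma_i-\psi_{D_s}\circ\gamma_i)'(t)
 =\one_{\R\setminus D_s}(\gamma_i(t))\,\gamma_i'(t)
\]
for almost all $t$. Multiplying by $b^s(i)$ and summing over the finitely many
relevant $s$ and $i$, we obtain $\frac d{dt}f(x(t))=r_{x(t)}(\gamma'(t))$
almost everywhere. By Step~4, integration gives
$|f(x)-f(x')|\le4\eps\norm{x-x'}$.

\smallskip
{\bf Step 6.} End of the proof.
\smallskip

We have
\[
 a\circ g=\sum_{s=1}^m\bigl((a^s-b^s)\circ g+h_s\bigr)+f+a^\infty\circ g .
\]
By \eqref{eq:pieces} and Step~5, the function $a\circ g$ lies within $6\eps$
of the algebraic sum of $M$ copies of $\mathcal G+\mathcal H$. This set is
$\omega^2$-thin and does not depend on $a$. Lemma~\ref{lem:thin}$(a)$ finishes
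the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factorization}]
Propositions~\ref{prop:thin} and \ref{prop:criterion} provide $Y$, $Q$ and $G$
with $g=Q\circ G$. Let $F$ be the homogenization of $G$. Since $Q$ is linear
and $q$ is the homogenization of $g$, we have $q=Q\circ F$.
\end{proof}

\section{Proof of Theorem~\ref{thm:absorption}}\label{sec:absorption}

We first transfer $\Sigma$ to $V\oplus Y$, and then apply the resulting map to
the coordinates of $c_0(Y)$ one after another.

\smallskip
{\bf Step 1.} A Lipschitz isomorphism of $V\oplus Y$.
\smallskip

By \eqref{eq:involution}, the map $\Sigma$ is a bijection with
$\Sigma^{-1}(x)=-\Sigma(-x)$. Define maps $S,T:V\oplus Y\to V\oplus Y$ by
\begin{align*}
 S(v,y)&=\bigl(R(v,Qy),\ y+F(v,Qy)\bigr),\\
 T(w,z)&=\bigl(-R(-w,-Qz),\ z-F(\Sigma^{-1}(w,Qz))\bigr).
\end{align*}
Both are Lipschitz and vanish at the origin. If $(w,z)=S(v,y)$, then
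$(w,Qz)=\Sigma(v,Qy)$ because $Q\circ F=q$, and hence $T(w,z)=(v,y)$.
Conversely, let $(v,y)=T(w,z)$. Then $\Sigma^{-1}(w,Qz)=(v,u)$ for some
$u\in U$, and $Qy=Qz-q(v,u)=u$. Hence $S(v,y)=(w,z)$. Thus $T=S^{-1}$.

By \eqref{eq:contraction}, the $V$-components $S_1$ and $T_1$ of these maps are
$\frac12$-Lipschitz in the first variable.

\smallskip
{\bf Step 2.} Iteration.
\smallskip

Let $\mathcal M\subset c_0(V)\oplus c_0(Y)\oplus c_0(Y)$ be the set of triples
$\bigl((v_n)_{n\ge0},(y_n)_{n\ge1},(z_n)_{n\ge1}\bigr)$ satisfying
\[
 S(v_{n-1},y_n)=(v_n,z_n),\qquad n\ge1 .
\]
For $v\in V$ and $(y_n)\in c_0(Y)$, the map
\[
 (v_n)_{n\ge0}\longmapsto\bigl(v,\ S_1(v_0,y_1),\ S_1(v_1,y_2),\dots\bigr)
\]
is a $\frac12$-contraction of $c_0(V)$. It is Lipschitz in the parameters
$(v,(y_n))$, uniformly in $(v_n)$. So it has a unique fixed point, which is a
Lipschitz function of the parameters. The sequence $(z_n)$ is then determined
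by $S$, belongs to $c_0(Y)$, and is also a Lipschitz function of the
parameters. Thus the projection sending a triple to $(v_0,(y_n))$ is a
bi-Lipschitz map of $\mathcal M$ onto $V\oplus c_0(Y)$.

The equations defining $\mathcal M$ can also be written as
$T(v_n,z_n)=(v_{n-1},y_n)$. For $(z_n)\in c_0(Y)$, the map
\[
 (v_n)_{n\ge0}\longmapsto\bigl(T_1(v_1,z_1),\ T_1(v_2,z_2),\dots\bigr)
\]
is again a $\frac12$-contraction of $c_0(V)$. The same argument shows that the
projection sending a triple to $(z_n)$ is a bi-Lipschitz map of $\mathcal M$
onto $c_0(Y)$. Therefore $V\oplus c_0(Y)$ and $c_0(Y)$ are Lipschitz
isomorphic.\qed

\end{document}
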